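# The capacities of broadcast, interference, relay and state-dependent multiple-access channels are uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm approximates, to within any fixed number of bits, the sum capacity of a two-receiver discrete memoryless broadcast channel from its rational transition matrix. The same holds for the two-user interference channel, the relay channel, and the two-user multiple-access channel with independent messages and state information at the encoders. Consequently, none of these problems has a single-letter or finite-letter solution with computable cardinality bounds. We construct channels in which every near-optimal code determines an action of a free group on the time slots, and then apply the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick for subgroup tests.

## 1. Introduction

Zaidi, Piantanida and Shamai [1] studied a multiple-access channel (MAC) whose state is known noncausally to encoder 1 and strictly causally to encoder 2. In their model, encoder 1 also knows the message of encoder 2. They later found its single-letter capacity region, with cardinality bounds [2].

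For state-dependent MACs with independent messages, only bounds and special cases are known; see [3, 4]. The same is true of the broadcast, interference and relay channels [5]. In each case the goal has been a computable formula for capacity [6].

**Previous results.** The strongest negative results for these channels refute particular formulas. The Han–Kobayashi inner bound is not tight (Nair, Xia and Yazdanpanah [7]). Neither is Marton's inner bound (Huang, Liu and Liu [8]). A recently proposed formula for the relay channel is false [9]. These results leave open that another formula, or a fixed multi-letter extension of a known one, gives the capacity.

Undecidability was known for channels with memory (Elkouss and Pérez-García [10]; see Agarwal [11] for its use against finite-letter formulas). It was also known for network coding and entropy problems with an unbounded number of nodes or variables (Li [12], Kühne and Yashfe [13], Yashfe [14]).

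**New results.** We prove uncomputability for memoryless channels with at most two messages. All alphabets are finite, all transition and state probabilities are rational, and capacity refers to vanishing average error. Logarithms are binary.

Let $\mathsf C$ denote any one of the following quantities.

- **(a)** The private-message sum capacity of a two-receiver broadcast channel.
- **(b)** The sum capacity of a two-user interference channel.
- **(c)** The capacity of a three-node relay channel.
- **(d)** The largest rate of user 2 in a two-user MAC with independent messages and an i.i.d. state unknown to the decoder. Encoder 1 knows the state noncausally. Encoder 2 knows it in any one prescribed way: not at all, strictly causally, causally, or noncausally.
- **(e)** The same quantity when encoder 1 knows the state strictly causally (or causally) and encoder 2 does not know it.

**Theorem 1.** In each of these models, there is an algorithm that takes a Turing machine $\mathsf M$ and an integer $\Delta\ge1$, and outputs a channel and a rational number $\theta$ such that

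$$\mathsf M\text{ halts}\ \Rightarrow\ \mathsf C\ge\theta+\Delta,\qquad\qquad \mathsf M\text{ does not halt}\ \Rightarrow\ \mathsf C\le\theta .$$

In particular, the model of [1] becomes uncomputable once the message of encoder 2 is withheld from encoder 1.

By a *finite-letter formula* we mean the maximum of a computable continuous function of finitely many probability vectors and bounded rate variables, subject to finitely many non-strict inequalities between such functions. The functions and the alphabet sizes must be computable from the channel. This covers the usual mutual-information expressions with Markov conditions and cardinality bounds. It also covers their $k$-letter extensions, for any $k$ computable from the channel.

**Corollary 2.** In each of the models (a)–(e):

1. No algorithm approximates $\mathsf C$ to within a fixed additive constant.
2. Every computable lower bound on $\mathsf C$ is loose by arbitrarily many bits on some channels. So is every upper bound that is the infimum of a sequence computable from the channel.
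3. $\mathsf C$ has no finite-letter formula.

*Proof.* An approximation algorithm would decide halting, by Theorem 1 with $\Delta$ large. This proves part 1 and the claim about lower bounds.

Suppose an upper bound of the stated kind always exceeds $\mathsf C$ by less than $\Delta$. Then $\mathsf M$ fails to halt exactly when some term of the sequence is below $\theta+\Delta$. Non-halting would then be recursively enumerable, which is false.

A finite-letter formula is the infimum of a computable sequence: maximize over successively finer grids, relaxing the constraints and raising the objective by the discretization error. So part 3 follows from part 2. ∎

Our channels have large alphabets. The theorem does not address Gaussian channels, alphabets of a fixed size, or descriptions without cardinality bounds such as [15].

**Idea of the proof.** At time $i$ there are two arrays of tables, $A_i$ and $B_i$. A control symbol *requests* some entries of $A_i$ and has some entries of $B_i$ *delivered* to a receiver. The requested entries act as interference, so the receiver must reconstruct them from the deliveries.

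One way to arrange this is to let $B$ be a rearrangement of $A$ in time, and to rearrange the controls accordingly. We show that the controls of every near-optimal code have approximately this form. Moreover, the permutations involved define a group action. A weak side channel then adds a rate that measures the fixed-point statistics of this action, and the optimum of such statistics is uncomputable.

## 2. Two external results

Boldface denotes a sequence of length $n$. The index $\iota$ is uniform on $[n]$ and independent of everything else. The binary entropy function is $h_2$.

Let $\Gamma$ be the free group on a finite set $S$. A *test* consists of a finite set $\Omega\subset\Gamma$ and a function $D:\{0,1\}^\Omega\to[0,1]\cap\mathbb Q$. For a homomorphism $\sigma:\Gamma\to\mathrm{Sym}(N)$, put

$$\mathrm{val}(\sigma)=\frac1N\sum_{i=1}^N D\big((1[\sigma_w i=i])_{w\in\Omega}\big),\qquad \mathrm{val}=\sup_{N,\sigma}\mathrm{val}(\sigma).$$

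This is the sofic value of a subgroup test in [16], with $D$ the weighted average of the test's decision functions.

**Theorem A** (Bowen, Chapman, Lubotzky and Vidick [16, Section 7], using Bowen, Chapman and Vidick [17]). From a Turing machine $\mathsf M$ one can compute a test and a rational $\eta_0\in(0,1)$ such that $\mathrm{val}=1$ if $\mathsf M$ halts, and $\mathrm{val}\le1-\eta_0$ otherwise.

Its proof strengthens $\mathsf{MIP}^*=\mathsf{RE}$ [18].

**Theorem B** (Marton's transportation inequality [19]). If $\mathbf X\in\mathcal X^n$ has entropy $n(\log|\mathcal X|-h)$, then it can be coupled with a uniform $\mathbf Z\in\mathcal X^n$ so that $\Pr[X_\iota\ne Z_\iota]\le\sqrt h$.

Fix a test and a rational $\eta\in(0,1)$. By enlarging $\Omega$, assume that it contains the identity $1$, $S$ and $S^{-1}$, that it is closed under taking suffixes of reduced words, and that $d=|\Omega|\ge3$.

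## 3. Checks that force a group action

Let $\mathcal C=\{\pm1\}^{d+2d^2}$, with coordinates named $x^\ell,u^\ell_w,v^\ell_w$ for $\ell,w\in\Omega$. We call $\ell$ the *layer* and write $x=(x^\ell)_\ell$.

A *check* is a pair of functions $\mathcal C\to\{\pm1\}$. We list the following checks as $(\alpha_k,\beta_k)$, $1\le k\le K$, with the product checks first.

- **Product checks:** $(x^\ell u_s^{\ell'},\ u_w^\ell v_{sw}^{\ell'})$, for $\ell\ne\ell'$ and $s,w,sw\in\Omega$.
- **Copy checks:** $(\xi x^\ell,\ \xi u^\ell_w)$ and $(\xi x^\ell,\ \xi v_w^\ell)$, for $\ell,w\in\Omega$ and $\xi=\pm1$.

This ordering has the following property.

> **(T)** Each $\alpha_k$ is a function of $x$ and $(\beta_j)_{j>k}$. An element of $\mathcal C$ is determined by $x$ and all the $\beta_j$.

Let $\tilde D$ be the multilinear polynomial agreeing with $D$ on $\{0,1\}^\Omega$. Define the *reward* $g:\mathcal C\to\mathbb Q$ by

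$$g=\tilde D\big((u_1^w\,u_w^w)_{w\in\Omega}\big).$$

Suppose $u_w^\ell(C_i)=Z^\ell(p_w^\ell i)$, where the $Z^\ell(j)$ are independent uniform signs and the $p^\ell_w:[n]\to[n]$ are fixed maps. The arguments of $\tilde D$ then involve different layers, so they are independent. Hence

$$\mathbb E\,g(C_i)=D\big((1[p_1^wi=p_w^wi])_{w\in\Omega}\big).\tag{1}$$

For a random $\mathbf C\in\mathcal C^n$, let $\delta_k(\mathbf C)$ be the positive part of

$$\max\Big(\Pr[\beta_k(C^l_\iota)=1\text{ for }l=1,2,3]-\Pr[\alpha_k(C^l_\iota)=1\text{ for }l=1,2,3]\Big).$$

The maximum is over all couplings $(\mathbf C^1,\mathbf C^2,\mathbf C^3)$ of three copies of $\mathbf C$. Couplings of two copies are included, by repeating one of them. Put $\delta(\mathbf C)=\sum_k\delta_k(\mathbf C)$.

**Lemma 3.** There is an integer $\Lambda\ge1$, computable from the test, such that for every $n$ and every random $\mathbf C\in\mathcal C^n$,

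$$\mathbb E\,g(C_\iota)\le\mathrm{val}+\Lambda\big(\delta(\mathbf C)+\sqrt h\big),\qquad\text{where } h=d-\tfrac1nH(x(\mathbf C)).$$

*Proof.* Put $\gamma=\delta(\mathbf C)+3\sqrt h$. All constants in $O(\cdot)$ are computable from the test and do not depend on $n$. By Theorem B, couple $\mathbf C$ with a uniform $Z=(Z^\ell)_\ell$, where $Z^\ell\in\{\pm1\}^n$, so that $\Pr[x(C_\iota)\ne Z(\iota)]\le\sqrt h$.

*Step 1: each coordinate copies one coordinate of $Z$.* This step adapts the Fourier analysis of long-code tests [20]. Fix $y=u_w^\ell$ or $y=v_w^\ell$, and expand

$$f_i(z)=\mathbb E[y(C_i)\mid Z^\ell=z]=\sum_{J\subseteq[n]}\hat f_i(J)\prod_{j\in J}z(j).$$

Since $|f_i|\le1$, we have $\sum_J\hat f_i(J)^2\le1$.

Take two or three uniform vectors $z_l\in\{\pm1\}^n$, coupled in any way. Draw the $\mathbf C^l$ conditionally independently, from the law of $\mathbf C$ given $Z^\ell=z_l$. The copy checks give, for $\xi=\pm1$,

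$$\mathbb E\prod_l\frac{1+\xi f_\iota(z_l)}2\le\Pr[z_l(\iota)=\xi\text{ for all }l]+\gamma.\tag{2}$$

First take two vectors whose coordinate pairs are i.i.d. with correlation $-1/2$. Summing (2) over $\xi$ gives

$$\mathbb E\sum_J(-\tfrac12)^{|J|}\hat f_\iota(J)^2\le-\tfrac12+4\gamma.$$

Let $W_i=\sum_j\hat f_i(\{j\})^2$. The sum on the left is at least $-\frac12W_\iota-\frac18(1-W_\iota)$. Therefore $\mathbb E(1-W_\iota)\le11\gamma$.

Next take $z_1,z_2$ independent and $z_3=-\xi z_1z_2$ coordinatewise. These vectors are pairwise independent, and the probability on the right of (2) is zero. Thus

$$\mathbb E\Big[1+3\xi\hat f_\iota(\emptyset)+3\hat f_\iota(\emptyset)^2+\xi\sum_J(-\xi)^{|J|}\hat f_\iota(J)^3\Big]\le8\gamma .$$

Summing over $\xi$ gives $\mathbb E\sum_{|J|\text{ odd}}\hat f_\iota(J)^3\ge1-8\gamma$. With $t_i=\max_j\hat f_i(\{j\})$, we have

$$\sum_{|J|\text{ odd}}\hat f_i(J)^3\le t_iW_i+1-W_i\le t_i+2(1-W_i).$$

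So $\mathbb Et_\iota\ge1-30\gamma$. If $p(i)$ is an index attaining $t_i$, then $\Pr[y(C_\iota)\ne Z^\ell(p(\iota))]\le15\gamma$.

Call this map $p_w^\ell$ when $y=u^\ell_w$, and $\tilde p_w^\ell$ when $y=v^\ell_w$. Define $\mathbf C^*(Z)$ by

$$x^\ell=Z^\ell,\qquad u^\ell_w=Z^\ell\circ p^\ell_w,\qquad v^\ell_w=Z^\ell\circ\tilde p^\ell_w.$$

Then

$$\Pr[C_\iota\ne C^*_\iota]=O(\gamma),\qquad\delta(\mathbf C^*)=O(\gamma).\tag{3}$$

The second bound follows from the first, because any coupling of copies of $\mathbf C^*$ extends to a coupling of copies of $(\mathbf C,\mathbf C^*)$.

*Step 2: the $p_w^\ell$ may be taken to be permutations.* Obtain $Z'$ from $Z$ by negating layer $\ell$ outside the image of $p_w^\ell$. This does not change $u_w^\ell$. The check $(x^\ell,u_w^\ell)$, applied to $\mathbf C^*(Z)$ and $\mathbf C^*(Z')$, gives

$$\frac12\le\frac{|\operatorname{im}p_w^\ell|}{2n}+O(\gamma).$$

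So each $p_w^\ell$ can be changed at $O(\gamma n)$ points to become a permutation. We make these changes, and (3) remains true.

*Step 3: multiplication.* Write $p\approx p'$ if two maps differ at $O(\gamma n)$ points. Fix a product check. Let $\zeta\in\{\pm1\}^n$ be uniform and independent of $Z$. Obtain a uniform $Z'$ from $Z$ by multiplying $Z^{\ell'}(i)$ by $\zeta(i)$, and $Z^\ell(i)$ by $-\zeta(p_s^{\ell'}i)$, for all $i$.

The values of the check on $\mathbf C^*(Z)$ and $\mathbf C^*(Z')$ satisfy

$$\alpha'_i=-\alpha_i,\qquad\beta'_i=-\zeta(p_s^{\ell'}p_w^\ell i)\,\zeta(\tilde p_{sw}^{\ell'}i)\,\beta_i .$$

The event $\alpha_i=\alpha_i'=1$ never occurs. The event $\beta_i=\beta_i'=1$ has probability $1/4$ whenever the two arguments of $\zeta$ differ. By (3),

$$p_s^{\ell'}p_w^\ell\approx\tilde p_{sw}^{\ell'}\qquad(\ell\ne\ell';\ s,w,sw\in\Omega).\tag{4}$$

*Step 4: the action.* Given two layers $\ell,\ell''$, choose a third layer $\ell'$ and take $s=1$ in (4). This gives $p_w^\ell\approx p_w^{\ell''}$. Write $p_w$ for the permutation in one fixed layer.

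Now (4) gives $p_sp_w\approx p_1p_{sw}$, and in particular $p_sp_1\approx p_1p_s$. The permutations $\pi_w=p_1^{-1}p_w$ therefore satisfy $\pi_1=\mathrm{id}$ and

$$\pi_s\pi_w\approx p_1^{-2}p_sp_w\approx\pi_{sw}.$$

Define $\sigma:\Gamma\to\mathrm{Sym}(n)$ by $\sigma_s=\pi_s$ for $s\in S$. Then $\sigma_{s^{-1}}\approx\pi_{s^{-1}}$, and induction on word length gives $\sigma_w\approx\pi_w$ for all $w\in\Omega$. By (1) and (3),

$$\mathbb Eg(C_\iota)\le\mathrm{val}(\sigma)+O(\gamma).\qquad∎$$

## 4. Enforcing all checks with one entropy constraint

The construction has a switch $\kappa\in\{0,2\}$ and integer parameters $\omega\ge2$, $q$ and $m$, chosen in Proposition 5. We take $q$ to be a power of two and $2^m\ge2q$. Let $\mathbb F$ be the field with $2^m$ elements. Identify the *address set* $\Sigma=\{\pm1\}\times[q]$ with a subset of $\mathbb F$.

**Controls.** A control is an element $e=(c,(r_k,\tilde r_k)_{k\le K})$ of $\mathcal E=\mathcal C\times[q]^{2K}$. We call $r_k$ and $\tilde r_k$ *tags*. Define

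$$a_k(e)=(\alpha_k(c),r_k),\qquad b_k(e)=(\beta_k(c),\tilde r_k),\qquad o(e)=(x(c),r_1,\dots,r_K).$$

Let $\mathcal O$ be the range of $o$.

**Tables.** A table is a function $\Sigma\to\mathbb F$. For $k\ge1$, let $\mathcal V_k$ be the space of tables whose restriction to $\{+1\}\times[q]$ is a polynomial of degree less than $k+2$. By interpolation, evaluation of $\mathcal V_k$ on a set $J\subseteq\Sigma$ has rank

$$\rho_k(J)=\min(|J^+|,k+2)+|J^-|,$$

where $J^\pm$ is the set of addresses in $J$ with sign $\pm1$. Let $\mathcal V_0$ be the space of polynomials of degree less than $2$ on $\Sigma$. Its evaluation on $J$ has rank $\min(|J|,2)$.

A *data symbol* contains, for each $k\le K$, a list of $\omega^k$ *forward* tables from $\mathcal V_k$ and a list of $\kappa\omega^k$ *backward* tables from $\mathcal V_0$. Let $\mathcal A$ be the vector space of data symbols. For $A,B\in\mathcal A$ and $e\in\mathcal E$:

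- The *request* $R(A,e)$ evaluates, for each $k$, the forward tables of $A$ at $a_k(e)$ and its backward tables at $b_k(e)$.
- The *delivery* $T(B,e)$ evaluates, for each $k$, the forward tables of $B$ at $b_k(e)$ and its backward tables at $a_k(e)$.

For fixed $e$, both are surjective linear maps from $\mathcal A$ onto the same space $\mathcal R$.

In the rest of this section, $(\mathbf A,\mathbf B,\mathbf E)\in\mathcal A^n\times\mathcal A^n\times\mathcal E^n$ has an **arbitrary** joint law. Write $\mathbf F=(\mathbf A,\mathbf B)$, and let $\mathbf C,\mathbf O,\mathbf R,\mathbf T$ be the sequences derived symbol by symbol. Define the *loss*

$$\lambda=\log|\mathcal A|-\tfrac1nH(\mathbf A)+\tfrac1nH(\mathbf R\mid\mathbf E,\mathbf T)\ \ge 0.$$

Call $\mathbf E^1,\dots,\mathbf E^L$ *replicas* if each $(\mathbf F,\mathbf E^l)$ has the law of $(\mathbf F,\mathbf E)$. Their dependence is otherwise arbitrary. Their use is in the spirit of the copy argument of Zhang and Yeung [21]. Put

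$$\phi_k(J)=\rho_k(J)+\kappa\,1[|J|=1],\qquad \Phi_i=\sum_{k=1}^K\omega^k\Big(\phi_k(\{a_k(E_i^l):l\le L\})-\phi_k(\{b_k(E_i^l):l\le L\})\Big).$$

**Lemma 4.** Any $L$ replicas satisfy

$$\mathbb E\Big(\frac1n\sum_i\Phi_i\Big)^+\le\frac{L(\lambda+\log|\mathcal E|)}m .$$

*Proof.* Condition on a value $\mathbf e$ of all the replicas. Their requests together form a linear function of $\mathbf A$, of some rank $N_R$. Their deliveries form a linear function of $\mathbf B$, of some rank $N_T$. Since $\min(|J|,2)=2-1[|J|=1]$ for nonempty $J$, the rank formulas give $N_R-N_T=\sum_i\Phi_i$.

Reveal the deliveries, then the requests, then $\mathbf A$. The chain rule gives

$$H(\mathbf A\mid\mathbf e)\le mN_T+\sum_lH(\mathbf R^l\mid\mathbf T^l,\mathbf e)+\big(n\log|\mathcal A|-mN_R\big).$$

Hence

$$m(N_R-N_T)^+\le n\log|\mathcal A|-H(\mathbf A\mid\mathbf e)+\sum_lH(\mathbf R^l\mid\mathbf T^l,\mathbf e),$$

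where we may take the positive part because the right side is nonnegative.

Average over $\mathbf e$. Conditioning on the replicas lowers $H(\mathbf A)$ by at most $Ln\log|\mathcal E|$. Each term of the last sum averages to at most $H(\mathbf R\mid\mathbf E,\mathbf T)$. ∎

Fix an integer $g_0\ge\max(1,\max|g|)$, and put

$$\varepsilon=\min\Big(\frac1{2g_0},\frac\eta{\Lambda^2}\Big).$$

**Proposition 5.** One can compute $\omega,q,m$ such that, for every $n$ and every joint law with $\lambda\le\log|\mathcal E|+1$:

1. $\frac1nH(\mathbf O\mid\mathbf F)+\varepsilon\,\mathbb Eg(C_\iota)\le\log|\mathcal O|+\varepsilon(\mathrm{val}+2\eta)$.
2. If $\kappa=2$, then $\frac1nH(\mathbf E\mid\mathbf F,\mathbf O)\le\varepsilon\eta$.

*Proof of part 1.* Let $\bar h=\log|\mathcal O|-\frac1nH(\mathbf O\mid\mathbf F)$. If $\bar h>1$, the claim follows from $\varepsilon g\le1$. So assume $\bar h\le1$.

*The tags are spread out.* For each $j$, the sequence $\mathbf r_j$ of $j$-th tags satisfies

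$$H(\mathbf r_j\mid\mathbf F,\mathbf C)\ge H(\mathbf O\mid\mathbf F)-n\log|\mathcal C|-n(K-1)\log q\ge n(\log q-\log|\mathcal C|).$$

A distribution on $[q]$ with largest atom $p$ has entropy at most $1+(1-p)\log q$. By subadditivity, the largest atom of the conditional law of $r_{j,i}$ given $(\mathbf F,\mathbf C)$, averaged over $i$ and $(\mathbf F,\mathbf C)$, is therefore at most

$$\chi=\frac{1+\log|\mathcal C|}{\log q}.$$

*Isolating check $k$.* Put $L=k+3$ and $\bar L=K+3$. Let $\mathbf C_{\mathbf f}$ have the law of $\mathbf C$ given $\mathbf F=\mathbf f$. For each $\mathbf f$, take a maximizing coupling $(\mathbf C^1,\mathbf C^2,\mathbf C^3)$ in the definition of $\delta_k(\mathbf C_{\mathbf f})$. Set $\mathbf C^l=\mathbf C^3$ for $3<l\le L$.

Complete these to $L$ replicas by drawing the tags of replica $l$ from their conditional law given $(\mathbf F,\mathbf C^l)$, independently for different $l$. Call $i$ *bad* if $r^l_{j,i}=r^{l'}_{j,i}$ for some $j$ and some $l\ne l'$. Then $\Pr[\iota\text{ is bad}]\le K\bar L^2\chi$.

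Let $1_{\alpha,i}$ be the indicator that $\alpha_k(C_i^l)=1$ for all $l$, and define $1_{\beta,i}$ likewise. Since $L\ge4$, we have $0\le\phi_j(J)\le L$ whenever $|J|\le L$. If $i$ is not bad, the $L$ addresses $a_j(E^l_i)$ are distinct for every $j$. The terms of $\Phi_i$ are then bounded as follows.

- For $j>k$, the value of $\phi_j$ on the $a_j$-addresses is $L$, because $j+2\ge L$. The $j$-th term is nonnegative.
- For $j=k$, its value on the $a_k$-addresses is $L-1_{\alpha,i}$. Its value on the $b_k$-addresses is at most $L-1_{\beta,i}$. This includes the case of a singleton, since $1+\kappa\le L-1$. The $k$-th term is at least $\omega^k(1_{\beta,i}-1_{\alpha,i})$.
- The terms with $j<k$ sum to at least $-2\bar L\omega^{k-1}$.

If $i$ is bad, we still have $\Phi_i\ge-2\bar L\omega^K$. So for every $i$,

$$1_{\beta,i}-1_{\alpha,i}\le\omega^{-k}\Phi_i+\frac{2\bar L}\omega+3\bar L\omega^K\,1[i\text{ is bad}].$$

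Average over $i$ and take the expectation given $\mathbf f$. Then take positive parts and average over $\mathbf f$. Lemma 4 gives

$$\mathbb E_{\mathbf f}\,\delta_k(\mathbf C_{\mathbf f})\le\frac{2\bar L}\omega+3K\bar L^3\omega^K\chi+\frac{\bar L(2\log|\mathcal E|+1)}m.$$

Choose $\omega$, then $q$, then $m$, so that each of the three terms is at most $\eta/(3K\Lambda)$. This is possible because $\mathcal E$ does not depend on $m$. Summing over $k$ gives $\mathbb E_{\mathbf f}\,\delta(\mathbf C_{\mathbf f})\le\eta/\Lambda$.

*Conclusion.* Apply Lemma 3 to each $\mathbf C_{\mathbf f}$. The entropy deficits $h$ in that lemma average to at most $\bar h$. By Jensen's inequality,

$$\varepsilon\,\mathbb Eg(C_\iota)-\bar h\le\varepsilon(\mathrm{val}+\eta)+\varepsilon\Lambda\sqrt{\bar h}-\bar h\le\varepsilon(\mathrm{val}+\eta)+\frac{\varepsilon^2\Lambda^2}4\le\varepsilon(\mathrm{val}+2\eta).$$

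*Proof of part 2.* Take two replicas $\mathbf E,\mathbf E'$ that share $(\mathbf F,\mathbf O)$ and are conditionally independent given it. For $\kappa=2$ and $|J|\in\{1,2\}$, we have $\phi_k(J)=4-|J|$. Thus

$$\Phi_i=\sum_k\omega^k\big(1[b_k(E_i)\ne b_k(E_i')]-1[a_k(E_i)\ne a_k(E_i')]\big).$$

If $E_i=E_i'$, then $\Phi_i=0$. Otherwise, by (T), some $b_k$ differs; take the largest such $k$. By (T) again, $a_j$ agrees for all $j\ge k$. Hence $\Phi_i\ge\omega^k-\sum_{j<k}\omega^j\ge1$.

Lemma 4 now gives

$$p:=\Pr[E_\iota\ne E'_\iota]\le\frac{2(2\log|\mathcal E|+1)}m.$$

By conditional independence and Fano's inequality,

$$H(\mathbf E\mid\mathbf F,\mathbf O)\le H(\mathbf E\mid\mathbf E')\le n\big(h_2(p)+p\log|\mathcal E|\big).$$

Increase $m$ until the bound on $p$ makes this at most $n\varepsilon\eta$. ∎

## 5. The channels

Use $\kappa=2$ in models (a), (b), (d), and $\kappa=0$ in models (c), (e). Fix the parameters given by Proposition 5.

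Since $0\le\varepsilon(g+g_0)\le1$, we can compute rational numbers $\nu(c)\in[0,\frac12]$ such that $\psi(c)=1-h_2(\nu(c))$ satisfies

$$|\psi(c)-\varepsilon(g(c)+g_0)|\le\varepsilon\eta\qquad(c\in\mathcal C).\tag{5}$$

Choose a power of two $Q$ such that

$$\log\Big(1+\frac{\max(|\mathcal A|^2,\ |\mathcal E||\mathcal R|^2)}Q\Big)\le\varepsilon\eta .$$

The inputs are

$$X_1=(A,B,P_1)\in\mathcal A^2\times\mathbb Z_Q,\qquad X_2=(E,P_2,U)\in\mathcal E\times\mathbb Z_Q\times\{0,1\}.$$

At each use, the channel draws independent uniformly random functions $\Theta_1:\mathcal A^2\to\mathbb Z_Q$ and $\Theta_2:\mathcal E\times\mathcal R^2\to\mathbb Z_Q$. It also passes $U$ through a binary symmetric channel with crossover probability $\nu(C)$, where $C$ is the $\mathcal C$-component of $E$. Call the resulting bit $\tilde U$. With $O=o(E)$, $R=R(A,E)$ and $T=T(B,E)$, the outputs are

$$\boxed{\;Y_1=\big(A,\ \Theta_1,\ P_1+\Theta_1(A,B)\big),\qquad Y_2=\big(O,\ T,\ \Theta_2,\ P_2+\Theta_2(E,R,T),\ \tilde U\big).\;}$$

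The five models assign these variables to terminals as follows.

- **(a)** One sender chooses $(X_1,X_2)$, and receiver $j$ sees $Y_j$.
- **(b)** Sender $j$ chooses $X_j$, and receiver $j$ sees $Y_j$.
- **(c)** The source chooses $X_2$ and the relay chooses $B$. The channel draws $A$ uniformly. The relay sees $A$ and the destination sees $Y_2$.
- **(d), (e)** The state is a uniform $A$. Encoder 1 chooses $B$, encoder 2 chooses $X_2$, and the decoder sees $Y_2$.

All of these channels are finite and memoryless, with rational probabilities. Define the rational numbers

$$\theta_2=\log|\mathcal O|+\log Q+\varepsilon g_0,\qquad\theta_1=\begin{cases}\log|\mathcal A|+\log Q&\text{in (a), (b)},\\0&\text{in (c), (d), (e)}.\end{cases}$$

**Theorem 6.** In each model,

$$\varepsilon(\mathrm{val}-\eta)\ \le\ \mathsf C-\theta_1-\theta_2\ \le\ \varepsilon(\mathrm{val}+6\eta).$$

### 5.1 Achievability

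Fix $\sigma:\Gamma\to\mathrm{Sym}(N)$ and $N'\ge3$. Index a block of $n=N'N$ times by $t=(j,i)\in\mathbb Z_{N'}\times[N]$. The *rounds* $j=0,\dots,N'-1$ are sent in that order. Define permutations of the times by

$$\tau_w(j,i)=(j-1,\sigma_wi),\qquad\tilde\tau_w(j,i)=(j-2,\sigma_wi).$$

They satisfy $\tau_s\tau_w=\tilde\tau_{sw}$.

Take $\mathbf A,\mathbf O,\mathbf P_1,\mathbf P_2,\mathbf U$ independent and uniform. Set

$$u^\ell_w(t)=x^\ell(\tau_wt),\qquad v^\ell_w(t)=x^\ell(\tilde\tau_wt).$$

For each check $k$, one of these permutations, call it $\tau^{(k)}$, satisfies $\beta_k(C_t)=\alpha_k(C_{\tau^{(k)}t})$ for all $t$. For a copy check this is the definition. For a product check take $\tau^{(k)}=\tau_w$.

Set $\tilde r_k(t)=r_k(\tau^{(k)}t)$. Then $\mathbf E$ is a function of $\mathbf O$, and

$$b_k(E_t)=a_k(E_{\tau^{(k)}t}).\tag{6}$$

Let the $k$-th forward list of $B_t$ be that of $A_{\tau^{(k)}t}$. Let the $k$-th backward list of $B_{\tau^{(k)}t}$ be that of $A_t$. By (6), the entries of $\mathbf T$ are a fixed rearrangement of the entries of $\mathbf R$.

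When $\kappa=0$ there are no backward tables. In that case, replace by zero each table for which $\tau^{(k)}$ wraps around in $\mathbb Z_{N'}$. Then $\mathbf B$ is a strictly causal function of $\mathbf A$, and only requests from the last two rounds go undelivered.

In every model, $\mathbf Y_2$ thus determines $\mathbf E$. It also determines $R_t$, and hence $P_{2,t}$, outside the last two rounds. Given $\mathbf E$, the bit $U_t$ passes through a known binary symmetric channel. By (1) and (5),

$$\frac1nI(\mathbf X_2;\mathbf Y_2)\ge\log|\mathcal O|+\Big(1-\frac2{N'}\Big)\log Q+\mathbb E\psi(C_\iota)\ge\theta_2+\varepsilon(\mathrm{val}(\sigma)-\eta)-\frac{2\log Q}{N'}.$$

In (a) and (b) we also have $\frac1nI(\mathbf X_1;\mathbf Y_1)=\theta_1$, and $\mathbf X_1$ is independent of $\mathbf X_2$. Treat a block as one symbol. Independent random codebooks, with interference treated as noise, then achieve both mutual informations.

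In (c), (d) and (e), the fixed rule for $\mathbf B$ creates a memoryless point-to-point channel on blocks. Its mutual information is achievable by Shannon's theorem.

Let $N'\to\infty$ and take the supremum over $\sigma$. This proves the lower bound.

### 5.2 Converse

We first show that an encoder cannot cancel the random functions in advance. This is a discrete form of the aligned-images argument of Davoodi and Jafar [22].

**Lemma 7.** Let $\boldsymbol\Theta$ be a sequence of $n$ independent uniformly random functions $\mathcal G\to\mathbb Z_Q$. Suppose it is independent of $(M,\mathbf G,\mathbf P)$, where $\mathbf G\in\mathcal G^n$ and $\mathbf P\in\mathbb Z_Q^n$. If $V_i=P_i+\Theta_i(G_i)$, then

$$H(\mathbf V\mid\boldsymbol\Theta,M)\ge H(\mathbf G\mid M)-n\log(1+|\mathcal G|/Q).$$

*Proof.* Condition on $M$. Realize $\mathbf P$ as $\Pi(\mathbf G)$, where the random function $\Pi$ is independent of $(\mathbf G,\boldsymbol\Theta)$. Conditioning on $\Pi$ can only lower the left side, and it does not change $H(\mathbf G)$. So we may take $\Pi$ to be fixed.

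Two sequences that differ in $j$ places give the same $\mathbf V$ with probability at most $Q^{-j}$. The expected number of sequences giving the same $\mathbf V$ as $\mathbf G$ is therefore at most $(1+|\mathcal G|/Q)^n$. By Jensen's inequality,

$$H(\mathbf G\mid\mathbf V,\boldsymbol\Theta)\le n\log(1+|\mathcal G|/Q).$$

Finally, $H(\mathbf V\mid\boldsymbol\Theta)=H(\mathbf G)-H(\mathbf G\mid\mathbf V,\boldsymbol\Theta)$. ∎

Now take any code of length $n$ with independent messages $M_1,M_2$. In the relay channel, call the only message $M_2$. Put

$$\mathcal I=\begin{cases}\frac1n\big[I(M_1;\mathbf Y_1)+I(M_2;\mathbf Y_2)\big]-\theta_1&\text{in (a), (b)},\\[2pt] \frac1nI(M_2;\mathbf Y_2)&\text{in (c), (d), (e)}.\end{cases}$$

By Fano's inequality, it suffices to show that $\mathcal I\le\theta_2+\varepsilon(\mathrm{val}+6\eta)$.

Write $\mathbf F=(\mathbf A,\mathbf B)$, $\mathbf G=(\mathbf E,\mathbf R,\mathbf T)$ and $\bar\psi=\mathbb E\psi(C_\iota)\le1$. In every model, the random functions are independent of the messages, the inputs and $\mathbf A$ taken together.

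**Receiver 2.** We have

$$H(\mathbf Y_2)\le H(\mathbf O,\mathbf T)+H(\boldsymbol\Theta_2)+n\log Q+n.$$

Given the messages, the inputs, $\mathbf A$ and the random functions, $\tilde{\mathbf U}$ has entropy $n(1-\bar\psi)$. Together with Lemma 7, this gives

$$H(\mathbf Y_2\mid M_2)\ge H(\boldsymbol\Theta_2)+H(\mathbf G\mid M_2)-n\varepsilon\eta+n(1-\bar\psi).$$

Hence

$$I(M_2;\mathbf Y_2)\le H(\mathbf O,\mathbf T)-H(\mathbf G\mid M_2)+n(\log Q+\bar\psi+\varepsilon\eta).\tag{7}$$

Since $H(\mathbf G\mid\mathbf F)=H(\mathbf E\mid\mathbf F)$,

$$H(\mathbf G\mid M_2)\ge I(\mathbf G;\mathbf F\mid M_2)\ge I(\mathbf G;\mathbf F)-I(M_2;\mathbf F)=H(\mathbf G)-H(\mathbf E\mid\mathbf F)-I(M_2;\mathbf F).$$

Also $H(\mathbf O,\mathbf T)\le H(\mathbf E,\mathbf T)=H(\mathbf G)-H(\mathbf R\mid\mathbf E,\mathbf T)$. Substituting both into (7),

$$I(M_2;\mathbf Y_2)\le H(\mathbf E\mid\mathbf F)-H(\mathbf R\mid\mathbf E,\mathbf T)+I(M_2;\mathbf F)+n(\log Q+\bar\psi+\varepsilon\eta).\tag{8}$$

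**Receiver 1, in (a) and (b).** Independence of the messages gives $H(\mathbf F\mid M_1)\ge I(M_2;\mathbf F\mid M_1)\ge I(M_2;\mathbf F)$. Also $H(\mathbf Y_1)\le H(\mathbf A)+H(\boldsymbol\Theta_1)+n\log Q$. By Lemma 7,

$$I(M_1;\mathbf Y_1)\le H(\mathbf A)-I(M_2;\mathbf F)+n(\log Q+\varepsilon\eta).\tag{9}$$

**Combining the bounds.** In (a) and (b), add (8) and (9). In the other models, $\mathbf A$ is uniform and $\mathbf F$ is independent of $M_2$, and we use (8) alone. In every case,

$$\mathcal I\le\tfrac1nH(\mathbf E\mid\mathbf F)-\lambda+\bar\psi+\log Q+2\varepsilon\eta.\tag{10}$$

If $\lambda>\log|\mathcal E|+1$, then $\mathcal I\le\log Q+2\varepsilon\eta$, and we are done. Otherwise Proposition 5 applies. We claim that

$$\mathcal I\le\tfrac1nH(\mathbf O\mid\mathbf F)+\bar\psi+\log Q+3\varepsilon\eta.\tag{11}$$

For $\kappa=2$, this follows from (10), $\lambda\ge0$ and part 2 of Proposition 5.

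For $\kappa=0$, we are in model (c) or (e). There $\mathbf E$ is a function of $M_2$, which is independent of $\mathbf F$. Since $\mathbf A$ is uniform and the request maps are surjective,

$$H(\mathbf G\mid M_2)\ge H(\mathbf R\mid M_2)=n\log|\mathcal R|\ge H(\mathbf T).$$

So (11) follows from (7) and $H(\mathbf O)=H(\mathbf O\mid\mathbf F)$.

Finally, (11), (5) and part 1 of Proposition 5 give

$$\mathcal I\le\log|\mathcal O|+\log Q+\varepsilon g_0+\varepsilon(\mathrm{val}+6\eta).$$

This proves Theorem 6. ∎

## 6. Proof of Theorem 1

Given $\mathsf M$, compute the test and $\eta_0$ from Theorem A. Build the channel of Section 5 with $\eta=\eta_0/8$, and put

$$\theta'=\theta_1+\theta_2+\varepsilon(1-2\eta).$$

By Theorem 6, $\mathsf C\ge\theta'+\varepsilon\eta$ if $\mathsf M$ halts, and $\mathsf C\le\theta'$ otherwise.

Output $j=\lceil\Delta/(\varepsilon\eta)\rceil$ independent parallel copies of this channel, regarded as one channel, together with $\theta=j\theta'$.

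Running $j$ codes side by side multiplies the lower bound by $j$. The converse in Section 5.2 made no use of causality. It therefore applies to $n$ uses of the product channel, regarded as $jn$ uses of the original one, and the upper bound is also multiplied by $j$. Since $j\varepsilon\eta\ge\Delta$, the theorem follows. ∎
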